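\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ca}{\mathcal A}
\newcommand{\co}{\mathcal O}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\fd}{\mathfrak d}
\newcommand{\twosum}[2]{\sum_{\substack{#1\\#2}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\begin{document}
\title{Almost-prime values of cubic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that every irreducible cubic polynomial over $\Z$ with no fixed prime divisor takes infinitely many values with at most three prime factors. In particular this holds for $n^3+2$. The previous bound was four, and our result is the cubic analogue of Iwaniec's theorem on $n^2+1$.
\end{abstract}

\section{Introduction}

Let $f\in\Z[x]$ be irreducible and without a fixed prime divisor. Bunyakovsky conjectured that $|f(n)|$ is prime infinitely often. Sieve methods give approximations to this conjecture in terms of the set $P_r$ of integers having at most $r$ prime factors, repeated factors being counted. The classical result, for which see Richert \cite[Theorem 6]{richert}, allows $r=\deg f+1$. Iwaniec \cite{iwaniec78} obtained $r=2$ for $n^2+1$, and Lemke Oliver \cite{lo} gave the details for general quadratics. To our knowledge the bound $\deg f+1$ has not been lowered for any $f$ of degree at least $3$.

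That bound is also the benchmark for the corresponding problem at prime arguments. There Irving \cite{irving} came within $O(\log\deg f)$ of it, and Kao \cite{kao} and Wu and Xi \cite{wuxi} reached $r=4$ for quadratics. In this paper we improve the classical bound itself for all cubics.

\begin{thm}\label{mainthm}
Let $f\in\Z[x]$ be an irreducible cubic such that, for each prime $p$, some value of $f$ is not divisible by $p$. Then for large $x$ we have
$$\#\{n\leq x:f(n)\in P_3\}\gg_f\frac{x}{\log x}.$$
This remains true if $f(n)$ is required to have no prime factor below $x^{1/101}$.
\end{thm}

The values $f(n)$ with $n\le x$ are trivially well distributed to moduli up to $x^{1-\epsilon}$, but the parity phenomenon prevents this from sufficing. Indeed, take the integers in $(1,x]$ with an even number of prime factors and multiply each by two primes just above $x$. The resulting sequence has the same size and the same level of distribution, and it contains no $P_3$. We therefore need moduli larger than $x$. Let $\nu(d)$ be the number of roots of $f$ modulo $d$ and put
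$$R_d=\#\{n\leq x:d\mid f(n)\}-\frac{x\nu(d)}{d}.$$

\begin{thm}\label{levelthm}
Let $f\in\Z[x]$ be an irreducible cubic and let $\epsilon>0$. There is a $\delta>0$ such that, for any complex numbers with $|b_d|\leq1$,
$$\sum_{m\leq x^{1-\epsilon}}\Bigl|\sum_{d\leq x^{1/100}}\mu^2(md)b_dR_{md}\Bigr|\ll_{f,\epsilon}x^{1-\delta}.$$
\end{thm}

Hooley \cite{hooley} found that roots of cubic congruences lead to Kloosterman sums of length $q^{1/3}$ to a modulus $q$. No nontrivial bound is known for these in general. Heath-Brown \cite{hb} estimated them, by a $q$-analogue of van der Corput's method, when $q$ has factors of suitable sizes. He applied this to a special family of roots to find large prime factors of $n^3+2$. His theorem was extended to monic cubics by Ermoshin \cite{ermoshin} and, by other methods, to all degrees by Hu \cite{hu} and Lee \cite{lee}. From \cite{lee} we borrow the device of attaching an algebraic integer to a root by the pigeonhole principle.

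For Theorem \ref{levelthm} we must treat almost all roots, including those to prime moduli. Each root corresponds to a point of a cubic ring, and each line through that point gives a Kloosterman sum with its own modulus. We show in Lemma \ref{cover} that almost every point lies on a long line whose modulus has the factors that Heath-Brown's method requires.

The level $x^{1.01}$ is too small for the weighted sieves of Greaves \cite{greaves82,greaves86}, which would need a level above $x^{1.025}$. Our second ingredient is therefore a sharper sieve. Like that of \cite{greaves82}, it comes from iterating a Buchstab identity for Richert's logarithmic weights. The gain is due to rule (R3) of Section \ref{secsieve}, which recovers most of the terms that Rosser's truncation discards.

\section{Notation and Preliminaries}

The letter $p$ is reserved for primes, and implied constants are allowed to depend on $f$. We write $e(y)=e^{2\pi iy}$ and $y_+=\max(y,0)$, and $\gamma_0$ is Euler's constant. Let $\ca$ be the sequence of values $|f(n)|$ with $n\leq x$. For a sequence $\mathcal B$, let $\mathcal B_d$ consist of the terms divisible by $d$, and let $S(\mathcal B,z)$ count the terms coprime to $P(z)=\prod_{p<z}p$.

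Under the hypotheses of Theorem \ref{mainthm}, the prime ideal theorem gives constants $c_f$ and $\mathfrak S>0$ for which
\begin{equation}\label{mertens}
\sum_{p<z}\frac{\nu(p)}{p}=\log\log z+c_f+O\Bigl(\frac1{\log z}\Bigr)
\end{equation}
and
\begin{equation}\label{Vz}
V(z)=\prod_{p<z}\Bigl(1-\frac{\nu(p)}p\Bigr)=\frac{e^{-\gamma_0}\mathfrak S}{\log z}\Bigl(1+O\Bigl(\frac1{\log z}\Bigr)\Bigr).
\end{equation}

We write the upper and lower functions of the linear sieve as $2e^{\gamma_0}\phi^+$ and $2e^{\gamma_0}\phi^-$. Thus $\phi^+(s)=1/s$ for $1\leq s\leq3$, $\phi^-(s)=0$ for $s\le 2$, and
\begin{equation}\label{dde}
(s\phi^\pm(s))'=\phi^\mp(s-1)\qquad(s>2).
\end{equation}
We set $\phi^+(s)=0$ for $s<1$. The function $\phi^+$ decreases on $[1,\infty)$, and
\begin{equation}\label{phi4}
\phi^+(4)=\frac14\Bigl(1+\int_2^3\frac{\log(t-1)}t\,dt\Bigr)=0.2868\ldots<0.29.
\end{equation}

The following is the case of Iwaniec's linear sieve \cite[Theorem 1]{iwaniec80} with density function $\mu^2\nu$.

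\begin{lem}\label{linear}
Let $\mathcal B$ be a finite sequence of squarefree integers, let $Y>0$, and write $\#\mathcal B_l=\mu^2(l)\nu(l)Y/l+r_l$. Suppose that $0<\epsilon<\frac18$, $M,D>1$ and $2\leq z\leq(MD)^{1/2}$, and put $s=\log MD/\log z$. Then
\begin{align*}
S(\mathcal B,z)&\leq YV(z)\bigl(2e^{\gamma_0}\phi^+(s)+O(\epsilon)+o(1)\bigr)+R^+,\\
S(\mathcal B,z)&\geq YV(z)\bigl(2e^{\gamma_0}\phi^-(s)+O(\epsilon)+o(1)\bigr)-R^-,
\end{align*}
where $o(1)$ tends to zero as $MD\to\infty$ with $\epsilon$ fixed. Each of $R^\pm$ is a sum of $O_\epsilon(1)$ expressions
$$\twosum{m<M}{m\mid P(z)}\ \twosum{d<D}{d\mid P(z)}a_mb_dr_{md},$$
whose coefficients are bounded by $1$ and depend only on $M$, $D$ and $\epsilon$.
\end{lem}

We also need a form of Heath-Brown's estimate \cite{hb} for short Kloosterman sums.

\begin{lem}\label{vdc}
Let $q_0$ be odd and squarefree. For each $p\mid q_0$ let $c_p,w_p$ be integers with $p\nmid c_p$, and put
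$$\chi(a)=\prod_{p\mid q_0}e\Bigl(\frac{c_p\overline{(a-w_p)}}{p}\Bigr),$$
a factor being zero when $a\equiv w_p\pmod p$. For $i=1,2$ let $\chi_i$ be bounded by $1$ and have a period $Q_i$ coprime to $q_0$. Then, for $L\ge1$ and $\kappa>0$,
$$\sum_{|a|\leq2L}\chi_1(a)\chi_2(a)\chi(a)\ll_\kappa Lq_0^\kappa\Bigl(\Bigl(\frac{Q_1}L\Bigr)^{1/2}+\Bigl(\frac{Q_2}L\Bigr)^{1/4}+\Bigl(\frac{q_0^{1/2}}L+\frac1{q_0^{1/2}}\Bigr)^{1/4}\Bigr).$$
\end{lem}

\begin{proof}
We may assume $Q_1,Q_2\leq L$. Call the sum $S$. Cauchy's inequality over the classes modulo $Q_1$ removes $\chi_1$, and a second application modulo $Q_2$ removes $\chi_2$. This gives
$$\Bigl|\frac SL\Bigr|^4\ll\frac{Q_1^2}{L^2}+\frac{Q_2}L+\frac{Q_1Q_2}{L^3}\sum_{1\leq k_1\leq4L/Q_1}\ \sum_{1\leq k_2\leq4L/Q_2}|S(k_1,k_2)|,$$
where $S(k_1,k_2)$ is the sum of
$$\chi(a)\overline{\chi(a+k_1Q_1)\chi(a+k_2Q_2)}\chi(a+k_1Q_1+k_2Q_2)$$
over an interval of length $O(L)$. If $p\nmid k_1k_2$, the rational function in the phase at $p$ has a simple pole at $w_p$ with residue $c_p$ or $2c_p$. Completing the sum and using Weil's bound at such primes, we get
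$$S(k_1,k_2)\ll(L/q_0+1)q_0^{1/2+\kappa}(q_0,k_1k_2)^{1/2}.$$
The lemma follows on summing over $k_1$ and $k_2$.
\end{proof}

\section{The Weighted Sieve}\label{secsieve}

Put $\eta=1/100$. We construct a weight $w(\sigma)$ on the finite sets $\sigma\subset[\eta,\infty)$. In the application, $\sigma$ will record the logarithmic sizes of the prime factors of $f(n)$. All sums over $b$ in this section run through elements of $\sigma$, and we usually omit $\sigma$ from the notation.

Let $E(z)$ be $1$ if $\sigma$ has no element below $z$, and $0$ otherwise. Let
$$g(K,z)=\begin{cases}K&\text{if $\sigma$ has no element below $z$,}\\ v&\text{if $v$ is the only element of $\sigma$ below $z$,}\\ 0&\text{otherwise.}\end{cases}$$
We have
\begin{equation}\label{buch}
g(K,z)=K-\sum_{b<z}g(K-b,b),
\end{equation}
since the least element $v$ contributes $K-v$ to the sum, the next contributes $v$, and the others contribute nothing. It is also clear that
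\begin{equation}\label{mono}
g(K,z)\leq g(K,z')\qquad(z'\leq z\leq K).
\end{equation}

For a nonempty $\tau\subset\sigma$ write $a=\min\tau$ and $K=K_\tau=1-\sum_{u\in\tau}u$, and define
$$h_\tau=\begin{cases}g(K,\min(a,K/2))&\text{if $\#\tau$ is odd,}\\ g(K,a)&\text{if $\#\tau$ is even.}\end{cases}$$
We start from
$$w_0=1-\sum_{b<1}h_{\{b\}}$$
and make the following substitutions for as long as any $h_\tau$ remains.
\begin{itemize}
\item[(R1)] If $\#\tau$ is odd, replace $h_\tau$ by $K-\sum_{b<\min(a,K/2)}h_{\tau\cup\{b\}}$.
\item[(R2)] If $\#\tau$ is even and $K<a+\frac14(a-2\eta)$, replace $h_\tau$ by $0$.
\item[(R3)] If $\#\tau$ is even and $K\geq a+\frac14(a-2\eta)$, replace $h_\tau$ by
\begin{equation}\label{R3}
K-\sum_{b<a}\Bigl(h_{\tau\cup\{b\}}+\Bigl(b-\frac K2\Bigr)_+E\Bigl(\frac{K-b}2\Bigr)\Bigr).
\end{equation}
\end{itemize}
Every set which arises has $K>0$, and those of even size have $a<K$. In particular the process terminates, and we call the result $w$. Elements are adjoined in decreasing order, so each $h_\tau$ arises at most once, and it does so with sign $(-1)^{\#\tau}$. Hence
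\begin{equation}\label{shape}
w(\sigma)=\sum_{\tau\subset\sigma}(-1)^{\#\tau}\bigl(\lambda_1(\tau)+\lambda_2(\tau)E(K_\tau/2)\bigr).
\end{equation}
Here the $\lambda_i$ are piecewise linear functions of $\tau$ alone, with values in $[0,1]$, supported where $K_\tau>0$. Moreover $\lambda_2(\tau)=0$ unless $\#\tau$ is odd and $\min\tau>K_\tau/2$.

\begin{lem}\label{weight}
For every $\sigma$ we have
$$w\leq w_0\leq\Bigl(1-\sum_{b<1}(1-b)\Bigr)_+.$$
\end{lem}

\begin{proof}
By (\ref{buch}) the rule (R1) changes nothing, and (R2) cannot increase the total. For the first inequality it remains to show that (\ref{R3}) is at most $g(K,a)$. If $b<K/2$ then $h_{\tau\cup\{b\}}\geq g(K-b,b)$ by (\ref{mono}). With (\ref{buch}) this settles the case $a\leq K/2$. If $b\geq K/2$, the summand in (\ref{R3}) equals $g(K/2,(K-b)/2)$, which is at least $g(K/2,K/2)$. So when $a>K/2$ the expression (\ref{R3}) is at most
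$$g(K,K/2)-k\,g(K/2,K/2),\qquad k=\#(\sigma\cap[K/2,a)).$$
If $k=0$ this equals $g(K,a)$. If $k=1$ and no element is below $K/2$, it equals $K/2\le g(K,a)$. In every other case it is at most $0$.

In the same way (\ref{buch}) and (\ref{mono}) give
$$w_0\leq g(1,1/2)-\sum_{1/2\leq b<1}g(1-b,(1-b)/2).$$
If $\sigma$ has no element below $1/2$, the right side is $1-\sum_{b<1}(1-b)$. If it has two or more, the right side is at most $0$. If it has exactly one, say $v$, each summand is $v$ or $1-b$. Either some summand is $v$, and the right side is at most $0$, or the right side is again $1-\sum_{b<1}(1-b)$.
\end{proof}

\section{Sieve Estimates}

For a function $A(\sigma)$ define
$$I_y^\pm(A)=\sum_k\frac1{k!}\int_{\substack{u_1+\dots+u_k=y\\u_i\geq\eta}}A(\{u_1,\dots,u_k\})\frac{du_1\cdots du_{k-1}}{u_1\cdots u_k},$$
where $k\geq1$ is odd for $I^+$ and even for $I^-$. These integrals describe Selberg's extremal examples for the linear sieve. For $z\geq\eta$ we have
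\begin{equation}\label{Iphi}
I_y^\pm(E(z))=\frac1z\phi^\pm\Bigl(\frac yz\Bigr).
\end{equation}
Indeed $zI_y^\pm(E(z))$ depends only on $y/z$ and has the right values for $y/z\leq2$, while separating the least $u_i$ shows that it satisfies (\ref{dde}). We abbreviate $I^-_{1+\eta}$ to $I$.

Fix a small $\epsilon>0$ and put $X=x^{1-\epsilon}$. We shall estimate
$$S=\twosum{n\leq x}{(f(n),P(X^\eta))=1}w(\sigma_n),\qquad\sigma_n=\Bigl\{\frac{\log p}{\log X}:p\mid f(n)\Bigr\}.$$
The next lemma uses Theorem \ref{levelthm}, which is proved independently in Sections \ref{seccover} and \ref{seclevel}.

\begin{lem}\label{lower}
We have
$$S\geq\frac{2\mathfrak Sx}{\log X}\bigl(I(w)+O(\epsilon)+o(1)\bigr).$$
\end{lem}

\begin{proof}
A set $\tau$ in (\ref{shape}) corresponds to a squarefree $l=X^{1-K_\tau}\leq X$ with no prime factor below $X^\eta$. Thus
$$S=\sum_l\mu(l)\Bigl(\lambda_1(\tau)S(\ca_l,X^\eta)+\lambda_2(\tau)S(\ca_l,X^{\max(\eta,K_\tau/2)})\Bigr).$$
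In each nonzero term $S(\ca_l,X^z)$, the integer $l$ is coprime to $P(X^z)$. We need an upper bound when $\mu(l)=-1$ and a lower bound when $\mu(l)=1$.

Split $l$ into dyadic ranges $Q\leq l<2Q$. Apply Lemma \ref{linear} to the squarefree kernels of the terms of $\ca_l$, with $Y=x\nu(l)/l$, $M=2X/Q$ and $D=X^\eta$. The condition $X^z\leq(MD)^{1/2}$ holds if $M\geq D$. If $M<D$ then $z=\eta$; we then sift only to $(MD)^{1/2}$ for the upper bound and take $0$ as the lower bound. By (\ref{Vz}) and (\ref{Iphi}), the main term is in all cases
$$\frac{2\mathfrak Sx}{\log X}\,\frac{\nu(l)}l\Bigl(I^\pm_{K_\tau+\eta}(E(z))+O(\epsilon)+o(1)\Bigr),$$
with the sign $+$ when $\#\tau$ is odd.

In the remainder term, the condition that $d$ divides the sifting product either just says that $d$ is squarefree or depends only on $Q$. For each $Q$ the remainders therefore contribute $O_\epsilon(1)$ sums bounded by
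$$x^{o(1)}\sum_{m\leq4X}\Bigl|\sum_{d<X^\eta}\mu^2(md)b_dR_{md}\Bigr|.$$
These are negligible by Theorem \ref{levelthm}.

By (\ref{mertens}), the sum of the main terms over $l$ tends to an integral over $\tau$ against $\prod_{u\in\tau}du/u$. The same integral results from substituting (\ref{shape}) into $I(w)$ and integrating first over $\sigma\setminus\tau$. This is because $\sigma\setminus\tau$ has sum $K_\tau+\eta$, and its size has the parity of $\#\tau$.
\end{proof}

\begin{lem}\label{numerics}
We have $I(w)>1/1000$.
\end{lem}

\begin{proof}
We may ignore sets containing $\eta$. Suppose that $\sigma'\subset(\eta,\infty)$ has even size and sum $K+\eta$, and let $c\in\sigma'$. The other elements sum to $K-c+\eta$. It follows that
\begin{itemize}
\item[$(*)$] the number of elements of $\sigma'\setminus\{c\}$ below $(K-c)/2$ is zero if $\#\sigma'=2$, and is at least two if $\#\sigma'\geq4$.
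\end{itemize}

Now let $\sigma$ have even size and sum $1+\eta$. If $\#\sigma\geq4$ then $(*)$ gives $h_{\{c\}}=g(1-c,c)$ for all $c\in\sigma$, so that $w_0=g(1,1)=0$. If $\#\sigma=2$ then $h_{\{c\}}=1-c$, so that $w_0=\eta$. Hence
\begin{equation}\label{gain}
I(w_0)=\eta\int_\eta^{(1+\eta)/2}\frac{dv}{v(1+\eta-v)}=\frac{\log100}{101}>0.0455.
\end{equation}

The difference $w_0-w$ is a sum over the even sets $\tau$ which arise. The term for $\tau$ is the amount $\ell\geq0$ by which $h_\tau$ exceeds its replacement. Put $\sigma'=\sigma\setminus\tau$, which has sum $K+\eta$. When (R2) applies, the inequality $a<K$ forces $a>2\eta$ and hence $a>(K+\eta)/2$.

If $\#\sigma'\geq4$ then $\ell=0$. For (R2) this holds because $(*)$ gives $h_\tau=0$. For (R3), $(*)$ shows that the summand of (\ref{R3}) is $g(K-b,b)$, and (\ref{buch}) applies.

Suppose then that $\sigma'=\{v,b\}$ with $v<b$, so that $K=v+b-\eta$. By $(*)$ the expression (\ref{R3}) equals
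$$K-\sum_{c\in\{v,b\},\ c<a}\max(K-c,K/2).$$
Therefore $\ell=0$ except in the following cases.
\begin{itemize}
\item[(a)] Rule (R2) applies and $b\geq a$. Then $\ell=v$.
\item[(b)] Rule (R3) applies and $b<a$. Then $\ell=(K/2-v)_+$.
\item[(c)] Rule (R3) applies and $v<a\leq b$. Then $\ell=(v-K/2)_+$.
\end{itemize}
The set $\tau\setminus\{a\}$ has odd size and sum $1-K-a$, and its elements exceed $a$. We drop every other condition on it and use (\ref{Iphi}). This gives
\begin{equation}\label{loss}
I(w_0-w)\leq\iiint_{\substack{\eta<v<b\\ \eta<a<K}}\ell\,\phi^+\Bigl(\frac{1-K-a}a\Bigr)\frac{da\,dv\,db}{a^2vb}.
\end{equation}

\emph{Cases (a) and (b).} In case (b) we can have $\ell>0$ only if $a>b>K/2+\eta$. So in both cases $a>2\eta$, and we may write
$$\delta=1-\frac{2\eta}a,\qquad K=a(1+\delta y),$$
with $0<y<\frac14$ in (a) and $\frac14\leq y<1$ in (b). We integrate first over $b$, with $a$ and $K$ fixed. In case (a),
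$$\int\frac{\ell\,db}{vb}=\int_a^K\frac{db}b\leq\delta y.$$
In case (b) put $\ell=a\delta t$, so that $0<t<(1-y)/2$. Then
$$\frac va=\frac{1+\delta y}2-\delta t\geq\delta\Bigl(\frac{1+y}2-t\Bigr),\qquad\frac ba=1-\delta\Bigl(\frac{1-y}2-t\Bigr)\geq\frac{1+y}2+t,$$
and consequently
$$\int\frac{\ell\,db}{vb}\leq\delta\int_0^{(1-y)/2}\frac{t\,dt}{(1+y)^2/4-t^2}=\delta\log\frac{1+y}{2\sqrt y}.$$
Since $dK=a\delta\,dy$, the two cases contribute at most $J_1J_2$ to (\ref{loss}), where
$$J_1=\int_0^{1/4}y\,dy+\int_{1/4}^1\log\frac{1+y}{2\sqrt y}\,dy=\log2-\frac54\log\frac54-\frac{11}{32}<0.0705$$
and
$$J_2=\sup_{0<y<1}\int_{a>2\eta}\delta^2\phi^+(s)\frac{da}a,\qquad s=\frac{1+2\eta y}a-2-y.$$
In terms of $s$ we have $|da|/a=ds/(s+2+y)$ and $\delta=(1-2\eta(s+2))/(1+2\eta y)$. Hence
$$J_2\leq\int_1^{48}\Bigl(1-\frac{s+2}{50}\Bigr)^2\frac{\phi^+(s)}{s+2}\,ds.$$
We use $\phi^+(s)=1/s$ on $[1,3]$, the bound $1/3$ on $[3,4]$, and (\ref{phi4}) on $[4,48]$. The three ranges contribute at most
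\begin{align*}
\tfrac12\log\tfrac95-0.0392\log3+0.0008&<0.2517,\\
\tfrac13\bigl(\log\tfrac65-0.0378\bigr)&<0.0482,\\
0.29\bigl(\log\tfrac{25}3-1.2672\bigr)&<0.2474.
\end{align*}
Thus $J_2<0.548$ and $J_1J_2<0.0387$.

\emph{Case (c).} Write $v=\eta t$ and $b=\eta(t+y)$, so that $\ell=\eta(1-y)_+/2$. If $\ell>0$ and $t\leq10$, then $a\leq0.11$ and $K\leq0.2$, so the argument of $\phi^+$ in (\ref{loss}) exceeds $4$. For $t>10$ we use $\phi^+\leq1$. After integrating over $v<a\le b$, the contribution is at most
$$\frac12\int_0^1y(1-y)\Bigl(0.29\int_1^\infty\frac{dt}{t^2(t+y)^2}+\int_{10}^\infty\frac{dt}{t^4}\Bigr)dy.$$
The substitution $r=t(t+y)$ has $dt\leq dr/(2\sqrt r)$, and shows that the first inner integral is at most $1/(3(1+y))$. So case (c) contributes at most
$$\frac{0.29}6\Bigl(\frac32-2\log2\Bigr)+\frac1{36000}<0.0056.$$

With (\ref{gain}) we conclude that $I(w)>0.0455-0.0387-0.0056>0.001$.
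\end{proof}

\section{Proof of Theorem \ref{mainthm}}

By Lemmas \ref{lower} and \ref{numerics}, if $\epsilon$ is small and $x$ is large then
$$S\geq\frac{\mathfrak Sx}{1000\log x}.$$
Each term of $S$ is at most $1$, by Lemma \ref{weight}. An upper bound sieve shows that there are $O(x/\log x)$ terms, uniformly for small $\epsilon$. The number of $n$ for which $p^2\mid f(n)$ for some $p\in[X^\eta,X)$ is
$$\ll\sum_{X^\eta\leq p<X}\Bigl(\frac x{p^2}+1\Bigr)=o\Bigl(\frac x{\log x}\Bigr).$$

Consider any other $n$ counted by $S$, and suppose that $f(n)\notin P_3$. A prime $p\geq X$ has $1-\log p/\log X\leq0$. We may therefore include such primes, with their multiplicities, to obtain
$$\twosum{b\in\sigma_n}{b<1}(1-b)\geq4-\frac{\log|f(n)|}{\log X}\geq1-4\epsilon.$$
Lemma \ref{weight} gives $w(\sigma_n)\leq4\epsilon$, so these $n$ contribute at most $O(\epsilon x/\log x)$ to $S$. For a small enough fixed $\epsilon$ it follows that $f(n)\in P_3$ for $\gg x/\log x$ of the $n$ counted by $S$. As $X^\eta>x^{1/101}$, this proves Theorem \ref{mainthm}.

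\section{Lines with a Factorable Modulus}\label{seccover}

Let $f_3$ be the leading coefficient of $f$, which we may take to be positive, and let $\theta$ be $f_3$ times a root of $f$. We identify the ring $\co=\Z[\theta]$ with $\Z^3$ through the basis $1,\theta,\theta^2$, and write $|\alpha|$ for the largest absolute value of a coordinate. The norm form
$$G(u,v)=\Nm(u-v\theta)$$
is irreducible and monic in $u$, and $G(f_3n,1)=f_3^2f(n)$.

Let $[\xi]$ be the coefficient of $\theta^2$ in $\xi$. The pairing $[\xi\xi']$ is unimodular on $\co$. Hence for $\alpha,\beta\in\co$ there is a unique $\gamma=\alpha\times\beta\in\co$ with
$$[\gamma\xi]=\det(\alpha,\beta,\xi)\qquad(\xi\in\co).$$
This product is bilinear and alternating, and $1\times\theta=1$. Since $[\gamma\alpha]=[\gamma\beta]=0$, we can write
$$\gamma\alpha=u-v\theta,\qquad\gamma\beta=u'-v'\theta.$$
Setting $q=\Nm\gamma$, we have
\begin{equation}\label{idents}
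G(u,v)=q\Nm\alpha,\qquad G(u',v')=q\Nm\beta,\qquad q=u'v-uv'.
\end{equation}
The last identity follows from $(u'v-uv')[\gamma\xi]=\det(\gamma\alpha,\gamma\beta,\gamma\xi)=q[\gamma\xi]$.

The integer $q$ is constant on the line $\alpha+\Z\beta$. It will be the modulus of the Kloosterman sum attached to that line.

\begin{lem}\label{cover}
Fix a sufficiently small $\kappa>0$. For large $L$ put $B=L^\kappa$, $Z=B^{21}$ and $Y=L^{3/4-\kappa}$. For all but $O(L^{3-\kappa/3})$ of the $\alpha\in\co$ with $|\alpha|\leq L$, there is a $\beta=\theta+b$ with $1\leq b\leq B$ for which $q=\Nm(\alpha\times\beta)$ has the following properties.
\begin{itemize}
\item[(i)] We have $|q|\geq L^{5/2}$.
\item[(ii)] There is no $s>Z$ with $s^2\mid q$.
\item[(iii)] No squarefree $t>Z$ divides both $q$ and $\Nm\alpha$.
\item[(iv)] There are primes $p_1\in(Y,2Y]$ and $p_2\in(2Y,4Y]$ dividing $q$.
\end{itemize}
\end{lem}

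\begin{proof}
We first show that, outside an acceptable set of $\alpha$, properties (i)--(iii) hold for every $\beta$. Fix $\beta$. We have $u',v'\ll U=LB^2$. The pair $(u',v')$ determines $\gamma$, hence the line $\alpha+\Z\beta$, so it arises from $O(L)$ values of $\alpha$.

If (i) fails then $G(u',v')\ll L^{5/2}B^3$. For each $v'$ this leaves $O(L^{5/6}B)$ values of $u'$. Thus there are $O(L^{17/6}B^3)$ such $\alpha$. We may now assume $q\neq0$.

Suppose that (ii) fails. There are $O(U^2Z^{-1/3})$ nonzero pairs $(u',v')$ whose greatest common divisor exceeds $Z^{1/3}$. For any other pair, removing this divisor leaves a coprime pair $(u_1,v_1)$ with $s_1^2\mid G(u_1,v_1)$ for some $Z^{1/3}<s_1\ll U^{3/2}$. Given $s_1$, such coprime pairs lie in $L^{o(1)}$ lattices of determinant $s_1^2$. Each lattice contains $O(U_1^2/s_1^2+1)$ coprime pairs of size $O(U_1)$. Summing over $s_1$ and the common divisor, we find that (ii) fails for
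$$\ll L^{1+o(1)}\bigl(U^2Z^{-1/3}+U^{3/2}Z^{1/3}\bigr)\ll L^{3+o(1)}B^{-3}$$
values of $\alpha$.

For (iii), fix one of the $O(U^2)$ lines and one of the $L^{o(1)}$ squarefree divisors $t>Z$ of its $q$. On the line, $\Nm\alpha$ is a cubic polynomial with leading coefficient $\Nm\beta\ll B^3$. It is therefore divisible by $t$ at $\ll L^{1+o(1)}B^3/Z$ points. So (iii) fails for $\ll L^{3+o(1)}B^{-14}$ values of $\alpha$. All three bounds remain acceptable when summed over $\beta$.

We prove (iv) by a second moment argument. Let $\mathcal D$ be the set of ideals $\fd=(n,\theta-r)$, where $n=p_1p_2$ with the primes in the ranges of (iv), and $n\mid G(r,1)$. Such an ideal has index $n$, and $\gamma\in\fd$ implies $n\mid\Nm\gamma$. A nonzero $\gamma$ with $|\gamma|\le L^2$ lies in $O(1)$ of them. Put
$$X_\beta(\alpha)=\#\{\fd\in\mathcal D:\alpha\times\beta\in\fd\},\qquad\Theta=\sum_{\fd\in\mathcal D}\frac1n.$$
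The prime ideal theorem gives $\Theta\asymp(\log L)^{-2}$. We claim that for $\beta\neq\beta'$,
\begin{equation}\label{cov}
\sum_{|\alpha|\leq L}(X_\beta(\alpha)-\Theta)(X_{\beta'}(\alpha)-\Theta)\leq O(L^{3-\kappa/2}).
\end{equation}
The left side is the sum over $\fd,\fd'\in\mathcal D$ of
$$C(\fd,\fd')=\sum_{|\alpha|\leq L}\Bigl(1_{\alpha\times\beta\in\fd}-\frac1n\Bigr)\Bigl(1_{\alpha\times\beta'\in\fd'}-\frac1{n'}\Bigr).$$
The integer $\beta\times\beta'=b-b'$ is coprime to $nn'$. By considering $\alpha=\beta$ and $\alpha=\beta'$ we see that the map
$$\alpha\mapsto(\alpha\times\beta,\ \alpha\times\beta')\in\co/\fd\times\co/\fd'$$
is surjective. Its kernel is thus a lattice of determinant $nn'\asymp L^{3-4\kappa}$. Let $\mu_1\leq\mu_2\leq\mu_3$ be its successive minima.

If $\mu_3\leq L^{1-\kappa}$, every coset has $(2L)^3(1+O(L^{-\kappa}))/nn'$ points with $|\alpha|\le L$. Then $C(\fd,\fd')\ll L^{3-\kappa}/nn'$, which is acceptable in (\ref{cov}).

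Otherwise $\mu_1\ll L^{1-3\kappa/2}$, and counting the points of the kernel gives
$$C(\fd,\fd')\leq O(L^2\mu_1^{-2}+L^{4\kappa}).$$
A vector $k\beta$ lies in the kernel only if $n'\mid k$, and $n'>L$. So a shortest vector is not a multiple of $\beta$, nor, similarly, of $\beta'$. It therefore belongs to the kernel for only $O(1)$ pairs $(\fd,\fd')$. Hence $O(T^3)$ of the pairs under consideration have $\mu_1\leq T$. Those with $\mu_1\asymp T$ contribute at most $O(L^2T+L^{4\kappa}T^3)$, and summing over dyadic $T\ll L^{1-3\kappa/2}$ proves (\ref{cov}).

Now discard the $O(BL)$ points $\alpha$ which are multiples of some $\beta$. Every summand in (\ref{cov}) is at least $-O(Y^2)$, so (\ref{cov}) still holds for the remaining points. On these we have $X_\beta(\alpha)\ll1$, and so
$$\sum_\alpha\Bigl(\sum_\beta(X_\beta(\alpha)-\Theta)\Bigr)^2\ll BL^3+B^2L^{3-\kappa/2}.$$
If (iv) fails for every $\beta$ then the summand is $\gg B^2\Theta^2$. This happens for $O(L^{3-\kappa/3})$ points.
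\end{proof}

\section{Proof of Theorem \ref{levelthm}}\label{seclevel}

Let $\kappa$ be small in terms of $\epsilon$. Constants implied by $O(\kappa)$ in exponents are absolute. Choose $C$ with $|\Nm\alpha|\leq C|\alpha|^3$ on $\co$, and let $W$ be the product of the primes which divide $2f_3$ or are at most $2C$.

We transfer the factor $(m,W)$ from $m$ to $d$ and divide into dyadic ranges. We may thus suppose that $m\in(M,2M]$ and $d\in(D,2D]$ are squarefree, that $(m,W)=1$, and that
$$M\leq x^{1-\epsilon},\qquad D\leq Wx^{1/100}.$$
Let $\Phi$ be a smooth function supported on $[0,x]$, equal to $1$ on $[x^{1-\kappa},x-x^{1-\kappa}]$, with $\Phi^{(k)}\ll_kx^{-k(1-\kappa)}$ for $k\ge0$. By the divisor bound, counting $n$ with the weight $\Phi(n)$ introduces a total error $O(x^{1-\kappa+o(1)})$. It therefore suffices to save a power of $x$ in $\sum_{m,\rho}|R(m,\rho)|$, where
$$R(m,\rho)=\twosum{d,\rho'}{(d,m)=1}b_d\Bigl(\sum_{n\equiv\rho^*\ (\mathrm{mod}\ md)}\Phi(n)-\frac1{md}\int\Phi\Bigr).$$
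Here $\rho$ and $\rho'$ run over the roots of $f$ modulo $m$ and $d$, and $\rho^*$ is the class modulo $md$ which they determine. By Poisson summation the bracket equals
\begin{equation}\label{poisson}
\frac1d\sum_{0<|h|\leq H}e\Bigl(\frac{h\rho^*}{md}\Bigr)\int_0^{x/M}\Phi(my)e\Bigl(-\frac{hy}d\Bigr)dy+O(x^{-2}),
\end{equation}
where $H=MDx^{2\kappa-1}$. We may assume $H\geq1$, which forces $M\geq x^{0.98}$. With $L=(2M)^{1/3}$ we then have
\begin{equation}\label{sizes}
H\leq Dx^{-\epsilon/2},\qquad D\leq L^{1/32}.
\end{equation}

The ideal $(m,\theta-f_3\rho)$ has index $m$ in $\co$. By the pigeonhole principle it contains some $\alpha\neq0$ with $|\alpha|\leq L$, which we fix. Then $\Nm\alpha=jm$ with $0<|j|\leq2C$, so $m$ is the part of $\Nm\alpha$ coprime to $W$. Each $p\mid m$ divides $\Nm\alpha$ exactly once, whence
\begin{equation}\label{rootdet}
(p,\alpha)=(p,\theta-f_3\rho).
\end{equation}
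In particular $\alpha$ determines $(m,\rho)$.

The divisor bound gives $R(m,\rho)\ll x^{1+o(1)}/M$. The pairs whose $\alpha$ is exceptional in Lemma \ref{cover} therefore contribute $O(x^{1+o(1)}L^{-\kappa/3})$. Call the other pairs good. By (\ref{poisson}) and Cauchy's inequality, it is enough to prove that
\begin{equation}\label{target}
\sum_{(m,\rho)\text{ good}}\Bigl|\sum_{0<|h|\leq H}\twosum{d,\rho'}{(d,m)=1}c(h,d)e\Bigl(\frac{h\rho^*}{md}\Bigr)\Bigr|^2\ll MD^2x^{-\epsilon/4}
\end{equation}
whenever $|c(h,d)|\leq1$.

For each good pair choose a $\beta$ as in Lemma \ref{cover}. Sort the good pairs into classes according to the values of
$$\beta,\qquad\gamma=\alpha\times\beta,\qquad j,\qquad t=(m,q).$$
There are $O(L^{2+O(\kappa)})$ classes. Within one class $q,u',v'$ are fixed, and the members are indexed by certain integers $|a|\leq2L$ through
$$\alpha=\alpha_0+a\beta,\qquad u=u_0+au',\qquad v=v_0+av'.$$
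Let $q^*$ be the product of the primes which divide $q$ exactly once and do not divide $Wt\Nm\beta$. Properties (ii) and (iii) give
\begin{equation}\label{qstar}
t\,|q|/q^*\ll L^{O(\kappa)}.
\end{equation}

For rational $y$ put $\psi_p(y)=e(y')$, where $y'\in\Z[1/p]$ is such that $y-y'$ is $p$-integral. Then $e(y)=\prod_p\psi_p(y)$. The next lemma is our version of Hooley's transformation.

\begin{lem}\label{local}
Fix a class and a triple $(h,d,\rho')$. For $p\mid dqW$ there are functions $\Psi_p$ on $\Z$, bounded by $1$, such that every member of the class satisfies
\begin{equation}\label{product}
1_{(d,m)=1}\,e\Bigl(\frac{h\rho^*}{md}\Bigr)=\prod_{p\mid dqW}\Psi_p(a)+O(L^{-1}).
\end{equation}
The power of $p$ in $jf_3dq^2t^2$ is a period of $\Psi_p$. If $p\mid q^*$ and $p\nmid d$, then $p\nmid v'$ and for all integers $a$ we have
\begin{equation}\label{kloost}
\Psi_p(a)=\psi_p\Bigl(\frac{hjv'^2}{f_3dq(v_0+av')}\Bigr),
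\end{equation}
the right side being read as $0$ when $p\mid v_0+av'$.
\end{lem}

\begin{proof}
Define an integer polynomial $T(u,v,u',v')$ by
$$vT=(u'v-uv')^2u-v'^2G(u,v).$$
It is quadratic in $(u,v)$ and in $(u',v')$, so $T\ll(L^2B)^2(LB^2)^2$. By (\ref{idents}),
\begin{equation}\label{Tid}
vT=q^2u-qjmv'^2.
\end{equation}
Put $\xi=hT/(f_3dq^2m)$. Property (i) and (\ref{sizes}) show that $\xi\ll L^{-1}$.

For a member of the class and any prime $p$, set $\Psi_p=0$ if $p\mid(m,d)$. Otherwise set
$$\Psi_p=\psi_p\Bigl(\frac{h\rho_p}{md}-\xi\Bigr)=\psi_p\Bigl(\frac{h(f_3q^2\rho_p-T)}{f_3dq^2m}\Bigr).$$
Here $\rho_p\in[0,p)$ is the residue of $\rho$ if $p\mid m$, the residue of $\rho'$ if $p\mid d$, and $0$ if $p\nmid md$. The left side of (\ref{product}) is then $e(\xi)\prod_p\Psi_p$.

Clearly $\Psi_p=1$ if $p\nmid mdqW$. Suppose that $p\mid m$ and $p\nmid dq$. Since $u-v\theta$ is a multiple of $\alpha$, we have $u\equiv f_3\rho v\pmod p$. As $q=u'v-uv'$, it follows that $p\nmid v$. Now (\ref{Tid}) gives $T\equiv f_3q^2\rho\pmod p$, so again $\Psi_p=1$. This proves (\ref{product}).

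Next let $p\mid q^*$ and $p\nmid d$. Then $p\nmid\Nm\alpha\,\Nm\beta$, so $p$ divides each of $G(u,v)$ and $G(u',v')$ exactly once. If $p$ divided $v$ it would divide $u$, and then $p^3\mid G(u,v)$. Hence $p\nmid v$, and likewise $p\nmid v'$. By (\ref{Tid}),
$$\xi=\frac{hu}{f_3dmv}-\frac{hjv'^2}{f_3dqv}.$$
The first fraction is $p$-integral, so (\ref{kloost}) holds on the class. We use it to define $\Psi_p$ on all of $\Z$.

Finally take any other $p\mid dqW$, and two members whose indices are congruent modulo the power of $p$ in $jf_3dq^2t^2$. Both $T$ and $jm$ are integer polynomials in $a$. Hence if $p\mid(m,d)$ for one member, the same is true for the other. If not, then $m/t$ is a $p$-adic unit for both, and the two values of $m/t$ agree modulo the power of $p$ in $f_3dq^2t$, as do those of $T$. They also have the same $\rho_p$; when $p\mid t$ this follows from (\ref{rootdet}). So $\Psi_p$ takes the same value at both. We extend it periodically, with value $0$ on residue classes containing no member.
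\end{proof}

Insert (\ref{product}) into (\ref{target}). By (\ref{sizes}) the error terms contribute $O(M)$. In each class we extend the outer sum to all $|a|\leq2L$, by positivity, and expand the square. For two triples $(h_1,d_1,\rho_1')$ and $(h_2,d_2,\rho_2')$ this produces the sum
$$\Sigma=\sum_{|a|\leq2L}\ \prod_{p\mid d_1qW}\Psi_p^{(1)}(a)\prod_{p\mid d_2qW}\overline{\Psi_p^{(2)}(a)}.$$
Put $\Delta=h_1d_2-h_2d_1$. There are $O(HDL^\kappa)$ pairs of triples with $\Delta=0$, and for these we use $\Sigma\ll L$.

Suppose that $\Delta\neq0$. Take $p_1,p_2$ from property (iv). They divide $q^*$ by (\ref{qstar}), and they are too large to divide $d_1d_2\Delta$. Let
$$q_0=\frac{q^*}{(q^*,p_1p_2d_1d_2\Delta)}.$$
By (\ref{sizes}) we have $d_1d_2\Delta\ll L^{1/8}$. As $L^{5/2}\leq|q|\ll L^3B^3$, it follows that
$$L^{1/2}\leq q_0\ll L^{3/2+O(\kappa)}.$$
At a prime $p\mid q_0$ the two factors in $\Sigma$ combine to give
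$$\psi_p\Bigl(\frac{\Delta jv'^2}{f_3d_1d_2q(v_0+av')}\Bigr),$$
which has the form required in Lemma \ref{vdc}. The factors at $p_2$ have period $Q_2=p_2\ll L^{3/4}$.

Consider the remaining primes. One which divides $q^*$ but not $d_1d_2$ must divide $p_1\Delta$, and its factors have period $p$. One which divides $(q^*,d_1d_2)$ gives period $p^3$. For one not dividing $q^*$, the period divides $jf_3d_1d_2t^2(q/q^*)^2$. By (\ref{qstar}), the product of all these factors has a period $Q_1$, coprime to $q_0$, with
$$Q_1\ll p_1|\Delta|d_1d_2(q,d_1d_2)^2L^{O(\kappa)}\ll(q,d_1d_2)^2L^{7/8+O(\kappa)}.$$
Lemma \ref{vdc} now yields
$$\Sigma\ll(q,d_1)(q,d_2)L^{15/16+O(\kappa)}.$$

We sum over the triples, using $\sum_d\nu(d)(q,d)\ll DL^\kappa$, and then over the classes. By (\ref{sizes}), the left side of (\ref{target}) is
$$\ll L^{3+O(\kappa)}\bigl(HD+H^2D^2L^{-1/16}\bigr)\ll MHDL^{O(\kappa)}\ll MD^2x^{-\epsilon/2+O(\kappa)}.$$
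For small enough $\kappa$ this gives (\ref{target}). The proofs of Theorems \ref{levelthm} and \ref{mainthm} are complete.

\section{Possible Improvements}

The exponent $1/100$ was chosen to keep the arithmetic simple. Section \ref{seclevel} needs only $D\leq L^{1/32}$, so Theorem \ref{levelthm} holds with any exponent below $1/96$. The bound (\ref{loss}) could also be sharpened, since it counts many sets $\tau$ which never arise.

The construction and evaluation of the weight make no use of the degree. If the estimate of Theorem \ref{levelthm} were known for an irreducible polynomial of degree $k$ with no fixed prime divisor, it would follow that this polynomial takes infinitely many values in $P_k$. The obstacle is the exponential sum. In degree $k$ a line of length $L$ carries a modulus of size about $L^{k(k-1)/2}$, and already for $k=4$ the argument of Lemma \ref{cover} controls too little of its factorisation.

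We obtain nothing new for the values $f(p)$. To use Theorem \ref{levelthm} in the method of \cite{irving} one would have to sift $n$ as well as $f(n)$, and the lower bound there would still be limited by the Bombieri--Vinogradov theorem.

\end{document}
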